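# Knotted BIons and the augmentation curve

Claude

*Autonomous unpublished manuscript*

## Abstract

Strings that end on D-branes along the unknot can be traded for non-compact D-branes. We prove that the Wilson loop of every knot has such a brane expansion, to all orders in the string coupling and for any numbers of branes and anti-branes. For one brane we also sum the dependence on the Kähler modulus. Every order is governed by algebraic functions, and the leading one lies on the augmentation variety of knot contact homology. Hence, for every knot, the augmentation polynomial shares a factor with the classical limit of every recursion for the symmetrically colored HOMFLY-PT polynomials.

## 1 Introduction and summary

A Wilson loop in a large representation can be pictured in two ways. Each box of its Young diagram is a fundamental string, and each long row or column is a D-brane. In topological string theory the equivalence of these pictures becomes an identity between amplitudes. Gomis and Okuda found it for the unknot [2]. Okuda [1] extended it to toric geometries and interpreted it as a BIon: strings in a representation with $P$ rows pull $P$ of the $N$ branes off the $S^3$. The picture makes sense for strings ending along any knot, but the identity was established only for the unknot.

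We prove the following for **every knot**.

1. The Wilson loop vev has the genus expansion of an amplitude for $P$ branes and $M$ anti-branes. Its coefficient functions depend only on the knot (Theorem 1).
2. The one-brane amplitude is determined, at every order in $g_s$, by algebraic functions of the holonomy and the exponentiated Kähler modulus. Its mirror curve lies in the augmentation variety (Theorem 2).
3. The equation of this curve divides the classical limit of every HOMFLY-PT recursion. The curve also obeys the tangent formula conjectured by Ng [5] (Corollaries 3 and 4).

We also show that the particular formula conjectured for general knots in [1] is false.

Two lines of work lead up to these results. The first concerns large colors at fixed $N$. There the perturbative coefficients are rational functions of the holonomies, by work of Rozansky, Kricker and Garoufalidis [13, 14]; see [15] for a recent arithmetic refinement. A genus expansion at fixed representation appears in [16]. Theorem 1 combines these two ideas. An amplitude at finite $g_sN$ was conjectured in [11] and computed there in examples.

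The second line is the conjecture of Aganagic and Vafa [3, 4] that the classical limit of the HOMFLY-PT recursion is the augmentation polynomial. A common branch was predicted in [4] by an argument with holomorphic curves, and Ekholm and Shende later identified curve counts on the conormal with HOMFLY-PT polynomials [7]. Diogo and Ekholm [12] constructed a two-dimensional family of augmentations and related it to the Alexander polynomial. Hock and Shadrin [10] recently identified the two curves for torus knots.

Closest to our method, Gaiotto, Kannagi and Sanjurjo [8] derived planar loop equations for mesons attached to the knot. Webster and Zaimi [9] proved that the classical limit of the corresponding skein module is abelianized degree-zero knot contact homology. Their passage from that module to the actual knot invariants rests on conjectures. We take the idea of meson loop equations from these two papers. Our new step is to prove that the actual meson vevs have a planar limit, that they factorize, and that all their corrections are algebraic.

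Our identities are perturbative in $g_s$, and we do not identify their coefficients with independently defined curve counts. We also do not exclude further components of the augmentation variety or of the classical recursion. The full Aganagic–Vafa conjecture therefore remains open.

Section 2 states the transition, section 3 identifies the mirror curve, and section 4 treats recursions and the Fourier transform. The appendices prove the two theorems.

## 2 String/brane transitions for arbitrary knots

Let $W_R^{(N)}(K)$ be the vev of a zero-framed knot in $U(N)$ Chern–Simons theory. We mean by this its $U_v(\mathfrak{gl}_N)$ invariant with $v=e^{g_s/2}$, normalized so that the unknot $O$ gives the quantum dimension. Put
$$H_R=W_R^{(N)}(K)/W_R^{(N)}(O).$$
Then $H_\square(a,z)$ is the HOMFLY-PT polynomial, with $a=v^N$, $z=v-v^{-1}$ and skein relation $aH_+-a^{-1}H_-=zH_0$. We write $\Delta$ for the symmetric Alexander polynomial with $\Delta(1)=1$.

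Choose integers $P,M\ge0$ such that
$$R_P\ge M\ge R_{P+1},\qquad R_0=\infty. \tag{2.1}$$
Thus the first $P$ rows and $M$ columns cover $R$. Assume that $N\ge P$ and that $R$ has at most $N$ rows. To the rows and columns we assign holonomies and signs:
$$\begin{aligned}
y_i&=g_s\left(R_i-i+\tfrac12(N+P-M+1)\right),&\epsilon_i&=1,&&1\le i\le P,\\
y_{P+j}&=g_s\left(-R^T_j+j+\tfrac12(N+P-M-1)\right),&\epsilon_{P+j}&=-1,&&1\le j\le M.
\end{aligned}$$
The shifted Kähler modulus is $\tilde t=g_s(N-P+M)$.

**Theorem 1.** *For every knot there are series $F_{g,h}(y_1,\dots,y_h;t)\in\mathbb Q[[y,t]]$, independent of $R,N,P,M$, such that*
$$W_R^{(N)}(K)=W_R^{(N)}(O)\,\exp\sum_{g\ge0,\,h\ge1}\frac{g_s^{2g-2+h}}{h!}\sum_{i_1,\dots,i_h=1}^{P+M}\epsilon_{i_1}\cdots\epsilon_{i_h}F_{g,h}(y_{i_1},\dots,y_{i_h};\tilde t) \tag{2.2}$$
*as power series in $g_s$. They are symmetric, and even under $y\to-y$. The first two begin with*
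$$F_{0,1}=-t\log\Delta(e^{y})+O(t^2),\qquad F_{0,2}=-\log\Delta(e^{y_1-y_2})+O(t).$$
*Apart from these two logarithms, the coefficient of each power of $t$ in $F_{g,h}$ is a Laurent polynomial in the $e^{y_i}$ divided by a product of factors $\Delta(e^{y_i})$ and $\Delta(e^{y_i-y_j})$.*

The proof is in Appendix A.

The exponent in (2.2) is a sum over world-sheets of genus $g$ with $h$ boundaries, with a sign for each boundary on an anti-brane. For $M=0$ or $P=0$, the prefactor is the brane amplitude of [1], with exactly these holonomies and this shift of the modulus. So $N-P+M$ compact branes remain after the transition, whatever the knot is.

Knotting changes the interactions of the non-compact branes. The annulus between two of them acquires the factor $1/\Delta(e^{y_i-y_j})$, as expected for branes wrapping the knot complement [4, 12].

The next term of the disk amplitude is also a known invariant. For $N=2$ and $y=g_s(R_1-R_2+1)$, write the large color expansion of the Jones polynomial as $\log H_R=-\log\Delta(e^y)+g_sC(y)+\cdots$. Then
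$$F_{0,1}=-t\log\Delta(e^y)+\tfrac12t^2C(y)+O(t^3). \tag{2.3}$$
We now sum this series in $t$.

## 3 BIons and the augmentation curve

We first recall the augmentation variety, in the conventions of [5, §§3, 5]; see also [6]. Let $K$ be the closure of a braid $\beta$ with $n$ strands and writhe $\omega$. The braid group acts on polynomials in variables $a_{ij}$, $i\ne j$, by automorphisms $\phi_\beta$. The generator $\sigma_k$ acts by
$$\begin{aligned}
a_{k+1,i}&\mapsto a_{ki},&a_{ki}&\mapsto a_{k+1,i}-a_{k+1,k}a_{ki},&a_{k,k+1}&\mapsto-a_{k+1,k},\\
a_{i,k+1}&\mapsto a_{ik},&a_{ik}&\mapsto a_{i,k+1}-a_{ik}a_{k,k+1},&a_{k+1,k}&\mapsto-a_{k,k+1}
\end{aligned}\tag{3.1}$$
for $i\ne k,k+1$, and fixes the other variables. Adding a spectator strand $*$ defines two matrices through
$$\phi_\beta(a_{i*})=\sum_k\Phi^L_{ik}a_{k*},\qquad \phi_\beta(a_{*i})=\sum_ka_{*k}\Phi^R_{ki}.$$
Put
$$\mathbf A_{ij}=\begin{cases}a_{ij}&i<j\\1-\mu&i=j\\-\mu a_{ij}&i>j,\end{cases}\qquad
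\hat{\mathbf A}_{ij}=\begin{cases}Ua_{ij}&i<j\\U-\mu&i=j\\-\mu a_{ij}&i>j,\end{cases}$$
and $\Lambda=\mathrm{diag}(\lambda\mu^\omega U^{-(\omega-n+1)/2},1,\dots,1)$. An augmentation is a solution of
$$\hat{\mathbf A}=\Lambda\Phi^L\mathbf A,\qquad \mathbf A=\Lambda\,\phi_\beta(\mathbf A)\Lambda^{-1},\qquad \mathbf A=\hat{\mathbf A}\Phi^R\Lambda^{-1}. \tag{3.2}$$
The third equation follows from the first two by the identity $\phi_\beta(\mathbf A)=\Phi^L\mathbf A\Phi^R$.

The augmentation variety $\mathcal V_K$ consists of the points $(\lambda,\mu,U)\in(\mathbb C^*)^3$ at which (3.2) has a solution. The augmentation polynomial $\mathrm{Aug}_K$ cuts out the two-dimensional part of its closure. We set it to zero if $\mathcal V_K$ is dense.

Now let $R$ be one row of $r$ boxes, write $W_r$ for the vev, and set
$$s=g_sr,\qquad t=g_sN,\qquad \mu=e^s,\qquad U=e^{-t}.$$
Theorem 1 with $P=1$, $M=0$ shows that $H_{r+1}/H_r$ is a unit in $\mathbb Q[[s,t,g_s]]$. We can therefore expand at fixed $s$ and $t$:
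$$U^{1/2}\frac{W_{r+1}}{W_r}=U^{1/2}\,\frac{\sinh\frac{s+t}2}{\sinh\frac{s+g_s}2}\,\frac{H_{r+1}}{H_r}=\sum_{k\ge0}g_s^k\lambda_k,\qquad \lambda_k\in\mathbb Q[[s,t]][s^{-1}]. \tag{3.3}$$
The leading term is
$$\lambda_0=\frac{\mu-U}{\mu-1}\,\exp\partial_yF_{0,1}(s+t/2;t). \tag{3.4}$$

**Theorem 2.** *For every knot there is a finite extension $\mathbb L$ of $\mathbb Q(\mu,U)$ that contains all the $\lambda_k$. The equations (3.2) have a solution in $\mathbb L$ with $\lambda=\lambda_0$.*

The proof is in Appendices B and C. Since $F_{0,1}$ does not depend on $P$ or $M$, the same curve determines the disk amplitude of every brane in (2.2). We make no claim of algebraicity for $F_{g,h}$ with $h\ge2$ at distinct holonomies.

Let $A_K(\lambda,\mu,U)$ be the irreducible polynomial over $\mathbb Q$ that vanishes at $\lambda=\lambda_0$.

**Corollary 3.** *The polynomial $A_K$ divides $\mathrm{Aug}_K$. Its zero set has a branch through $(0,U,U)$ on which*
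$$\mu=U+(U-1)\,H_\square(U^{-1/2},0)\,\lambda+O(\lambda^2). \tag{3.5}$$

*Proof.* The solution in Theorem 2 is algebraic over the function field of $\{A_K=0\}$. It therefore specializes to complex solutions over a dense subset of that surface. This proves the first claim.

Setting $r=0$ in (3.3) and (3.4) gives $\exp\partial_yF_{0,1}(t/2;t)=H_\square(U^{-1/2},0)$. Since $\partial_yF_{0,1}$ is odd in $y$, the exponential in (3.4) takes the reciprocal value at $s=-t$, where $\mu=U$. Expanding (3.4) there gives (3.5). ∎

Ng conjectured that (3.5) gives the slope of the zero set of $\mathrm{Aug}_K$ at $(0,U,U)$ [5, §5]. Corollary 3 proves this whenever that zero set is a single smooth branch there, as his formulation presumes.

As a check, take the trefoil $\beta=\sigma_1^3$. Eliminating $a_{12}$ and $a_{21}$ from (3.2) gives
$$(\mu^4-\mu^3)\lambda^2-U(\mu^4-\mu^3+2\mu^2-2\mu^2U-\mu U+U^2)\lambda+U^2(U-\mu)=0 .$$
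The slope at $(0,U,U)$ is $(U-1)(2U-U^2)$, in agreement with $H_\square=2a^{-2}-a^{-4}+a^{-2}z^2$. Inserting the root that equals $1$ at $U=1$ into (3.4) gives
$$\partial_yF_{0,1}=\partial_y\left[-t\log\Delta+\tfrac12t^2(1-\Delta^{-2})\right]+O(t^3),\qquad \Delta=e^y-1+e^{-y}.$$
Independently, Habiro's formula [21] for $N=2$ reads
$$H_R=\sum_{k\ge0}(-1)^ke^{-g_sk(k+3)/2}\prod_{j=1}^k(2\cosh y-2\cosh jg_s).$$
It gives $C=1-\Delta^{-2}$, as (2.3) requires.

## 4 Recursions and the Fourier transform

The amplitude of a brane on the conormal of $K$ is the Fourier transform $\sum_rW_rV^r$. A difference equation for it is the same thing as a recursion for $W_r$. Nonzero recursions with coefficients polynomial in $\mu$, $U$ and $v$ exist by [17]. We write them using the operator $(\hat\lambda f)_r=U^{1/2}f_{r+1}$.

**Corollary 4.** *Let $K$ be any knot.*

*(a) If $\sum_jc_j\hat\lambda^jW=0$ with $c_j\in\mathbb Q[\mu,U,v]$, then $A_K$ divides $\sum_jc_j|_{v=1}\lambda^j$.*

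*(b) Allow coefficients in $\mathbb Q(\mu,U)((g_s))$, reading the recursion through the expansion (3.3). Then the monic recursion of least order is regular at $g_s=0$. Its classical limit is a power of $A_K$, up to a factor in $\mathbb Q(\mu,U)$.*

*Proof.* After division by $W_r$, the operator $\hat\lambda$ acts on $\mathbb L[[g_s]]$ by
$$f(s)\mapsto\Big(\sum_kg_s^k\lambda_k\Big)f(s+g_s).$$
Modulo $g_s$ this is multiplication by $\lambda_0$, which proves (a).

For (b), let $\mathcal M$ be the span of the $\hat\lambda^j\cdot1$, $j\ge0$, over $\mathbb Q(\mu,U)[[g_s]]$. By Theorem 2 it is free of some finite rank $d$. On $\mathcal M/g_s\mathcal M$ the operator $\hat\lambda$ is linear, with cyclic vector $1$. By Nakayama's lemma the vectors $\hat\lambda^j\cdot1$ with $j<d$ form a basis of $\mathcal M$. So the least recursion is regular, and it reduces to the characteristic polynomial of $\hat\lambda$ on $\mathcal M/g_s\mathcal M$. For large $m$,
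$$A_K(\hat\lambda)^m\mathcal M\subset\mathcal M\cap g_s^m\mathbb L[[g_s]]\subset g_s\mathcal M .$$
Hence $A_K$ is the only irreducible factor of that polynomial. ∎

In particular, if $\mathrm{Aug}_K$ is irreducible, it divides the classical limit of every polynomial recursion. It is then also the only factor in the classical limit of the least perturbative recursion.

For the unknot, the BIon amplitude has the same form as the conormal amplitude. Appendix A of [1] conjectures that this persists for all knots:
$$W_R^{(N)}(K)\overset{?}{=}\mathcal N_R\sum_QW_Q^{(N-P)}(K)\,\mathrm{Tr}_Q\,\mathrm{diag}(e^{-y_i}),$$
with $M=0$ and $\mathcal N_R$ independent of $K$. Take $N=2$, $P=1$ and $R=\square$. Every zero-framed knot has vev $1$ in the $U(1)$ theory, so the right side is independent of $K$. The left side is the Jones polynomial, so the conjecture is false. Equation (2.2) replaces it.

## Appendix A. Wilson loop vevs as brane amplitudes

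We use four published results. Let $\chi$ be the symmetrization map on unitrivalent graphs, and let
$$j(X)=\det\frac{\sinh(\mathrm{ad}X/2)}{\mathrm{ad}X/2}.$$

1. The Kontsevich integral $Z(K)$ is the exponential of $\chi$ applied to a series of connected graphs. Its $\mathfrak{gl}_N$ weight, with a factor $g_s$ per degree, is a central element whose trace in $R$ is $W_R^{(N)}(K)$ [18].
2. For an invariant polynomial $f$, the element $\chi(f)$ acts in $R$ by the scalar $(j^{-1/2}(\partial)f)(R+\rho)$. This is Duflo's theorem. On graphs, $j^{-1/2}(\partial)$ glues in wheels by all their legs [19].
3. For invariant $p$ and $f$, the restriction of $p(\partial)f$ to diagonal matrices is $\Pi^{-1}p(\partial)(\Pi f)$, where $\Pi=\prod_{i<j}(u_i-u_j)$ [20].
4. The series $\chi^{-1}Z(K)$ is the exponential, under disjoint union, of two kinds of terms [14]. The first are wheels with generating function $\frac12\log\frac{\sinh(x/2)}{x/2}-\frac12\log\Delta(e^x)$. The second are, for each $k\ge1$, finitely many connected trivalent graphs of Euler characteristic $-k$. Their edges carry series of legs $p(e^x)/\Delta(e^x)$, with $p$ a Laurent polynomial.

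**Ribbon graphs.** Put $u=g_s(R+\rho)$. By results 1 and 2, $\log H_R$ is a sum of weights of connected graphs evaluated at $R+\rho$. No trees occur: the single edge is absent at zero framing, and the other trees vanish by antisymmetry.

The degree of a graph is its number of legs minus its Euler characteristic $e$. In terms of $u$ it therefore comes with $g_s^{-e}$. Its $\mathfrak{gl}_N$ weight is a signed sum over oriented thickenings, with $e=2-2g-h$. Each boundary contributes $\sum_iu_i^\ell$, where $\ell$ is the number of legs on it. Thus
$$\log H_R=\sum_{g,h}\frac{g_s^{2g-2+h}}{h!}\sum_{i_1,\dots,i_h=1}^NG_{g,h}(u_{i_1},\dots,u_{i_h}),\qquad G_{0,1}=0, \tag{A.1}$$
with symmetric power series $G_{g,h}$ independent of $N$.

The right side is unchanged by a common translation of the $u_i$, because every leg meets a trivalent vertex. It is even in $u$, because $X\mapsto-X^T$ preserves the bracket and the trace form.

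**Rationality.** Let $\mathcal R_N=\mathbb Q[e^{\pm u_i},\Delta(e^{u_i-u_j})^{-1}]$. By result 4, the weight of $\chi^{-1}Z(K)$ on diagonal matrices is $j^{1/2}(u)\Psi$. Here $\Psi\in\mathcal R_N[[g_s]]$ is symmetric, with leading term $\prod_{i<j}\Delta(e^{u_i-u_j})^{-1}$. Put
$$\delta=\Pi\,j^{1/2}=\prod_{i<j}2\sinh\frac{u_i-u_j}2 .$$
Results 2 and 3 give
$$H_R=\frac{j^{-1/2}(g_s\partial_u)(\delta\Psi)}{j^{-1/2}(g_s\rho)\,\delta}.$$
At each order the numerator is antisymmetric, so it is divisible by $\delta$. The weights $R+\rho$ are Zariski dense, so we may compare with (A.1) as series in $u$ and $g_s$. The coefficient of $g_s^0$ in (A.1) is then $-\sum_{i<j}\log\Delta(e^{u_i-u_j})$, and every higher coefficient lies in $\mathcal R_N$.

To isolate $G_{g,h}$, let $u$ have entries $u_1,\dots,u_h$ with multiplicities $n_1,\dots,n_h$. The coefficient of $g_s^{2g-2+h}$ in (A.1) is a polynomial in the $n_i$, and $G_{g,h}$ is its coefficient of $n_1\cdots n_h$. By interpolation, $G_{g,h}$ is a finite linear combination of values of this polynomial. It is therefore even and translation invariant. It lies in $\mathcal R_h$, except for $G_{0,2}=-\log\Delta(e^{u_1-u_2})$.

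**Separating the branes.** The numbers $R_i-i+\frac12$ and $-R_j^T+j-\frac12$, for $i,j\ge1$, partition $\mathbb Z+\frac12$. By (2.1), those in the interval $(-N,M-P)$ are exactly the ones with $P<i\le N$ or $j\le M$. After translating $u$ by $g_s(P-M)/2$, we get for every power series $f$
$$\sum_{i=1}^Nf(u_i)=\sum_{i=1}^{P+M}\epsilon_if(y_i)+\frac1{g_s}\mathcal I_{\tilde t}f,\qquad
\mathcal I_tf=\left.\frac{g_s\sinh(t\partial/2)}{\sinh(g_s\partial/2)}f\right|_0 . \tag{A.2}$$
The last term is the sum of $f$ over the entries of $g_s\rho$ for $U(N-P+M)$, as one checks on exponentials.

The operator $\mathcal I_t$ is divisible by $t$, and is even in $g_s$ and in $\partial$. Define
$$\sum_gg_s^{2g}F_{g,h}(y;t)=\sum_{g,m\ge0}\frac{g_s^{2g}}{m!}\,\mathcal I_t^{\otimes m}\,G_{g,h+m}(y,\cdot), \tag{A.3}$$
where the operators act on the last $m$ arguments. Substituting (A.2) into (A.1) gives (2.2). The terms with $h=0$ drop out because they sum to $\log H_\emptyset=0$ in the $U(N-P+M)$ theory.

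Each power of $t$ in $F_{g,h}$ involves finitely many derivatives of the $G$'s, with the last arguments set to zero. Since $\Delta(1)=1$, the remaining claims of Theorem 1 follow.

Finally, the $t^2$ term of $F_{0,1}$ is $\frac12t^2G_{0,3}(y,0,0)$. The case $N=1$ of (A.1) gives $G_{1,1}=-\frac16G_{0,3}(0,0,0)$. The case $N=2$ then gives $C(y)=G_{0,3}(y,0,0)$, which proves (2.3).

## Appendix B. Operator formalism

This appendix derives an exact version, for symmetric colors, of the loop equations of [8, 9]. Appendix C needs the precise form of their quantum corrections.

### B.1 Mesons

We work with $U_v(\mathfrak{gl}_N)$ modules over $\mathbb Q[[g_s]]$, and all traces are quantum traces. Put $[m]=(v^m-v^{-m})/z$. From now on $V$ is the vector representation. Its braiding $c$ and left partial trace satisfy
$$c-c^{-1}=z,\qquad \mathrm{tr}_V\,c^{\pm1}=v^{\pm N},\qquad \mathrm{tr}_V1=[N].$$

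Let $S^r\subset V^{\otimes r}$ be the symmetric power, with $S^r=0$ for $r<0$. Let $x:V\otimes S^r\to S^{r+1}$ be the projection, and let $d$ be $[r+1]$ times the inclusion. On $V\otimes S^r$,
$$dx=v^{-r}+(1\otimes x)\,c\,(1\otimes d),\qquad (c_{S^r,V}\,c_{V,S^r})^{\pm1}=v^{\mp2}\pm zv^{\pm(r-1)}dx . \tag{B.1}$$
The first formula is the standard recursion for Hecke symmetrizers. The second holds because the double braiding has eigenvalue $v^{2r}$ on $S^{r+1}$ and $v^{-2}$ on its complement.

Put $\mathcal F_{\vec r}=S^{r_1}\otimes\cdots\otimes S^{r_n}$ and $\mathcal F=\bigoplus\mathcal F_{\vec r}$, and let $\kappa_i^\pm$ act by $v^{\pm r_i}$. Define $x_i:V\otimes\mathcal F\to\mathcal F$ by braiding $V$ over the first $i-1$ strands and applying $x$. Define $d_i$ by applying $d$ to strand $i$ and then undoing that braiding.

We abbreviate $x_i(1\otimes x_j)$ to $x_ix_j$ and $(1\otimes d_i)d_j$ to $d_id_j$. An operator on $\mathcal F$ acts on $V\otimes\mathcal F$ through the second factor. Naturality of the braiding and (B.1) give
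$$x_jx_i=x_ix_jc,\quad d_jd_i=c\,d_id_j\quad(i<j),\qquad x_ix_ic=v\,x_ix_i,\quad c\,d_id_i=v\,d_id_i, \tag{B.2}$$
$$d_jx_i=(1\otimes x_i)\,c^{\varepsilon_{ij}}(1\otimes d_j)+\delta_{ij}\kappa_i^-. \tag{B.3}$$
Here $\varepsilon_{ij}=1$ for $i\ge j$ and $\varepsilon_{ij}=-1$ otherwise.

The mesons are $B_{ij}=z\,x_id_j$ and $\hat B_{ij}=z\,\mathrm{tr}_V(d_jx_i)$. By (B.3),
$$B_{ii}=\kappa_i^+-\kappa_i^-,\qquad \hat B_{ii}=v^N\kappa_i^+-v^{-N}\kappa_i^-,\qquad \hat B_{ij}=v^{\varepsilon_{ij}N}B_{ij}\quad(i\ne j). \tag{B.4}$$
Call $\kappa_i^\pm$ and $B_{ij}$ with $i\neq j$ the *letters*. Let $\mathcal A$ be the free algebra on them over $\mathbb Q[v^{\pm1}]$. It acts on $\mathcal F$ for every $N$.

In the *classical specialization* we set $v=1$, $v^N=U^{-1/2}$ and $\kappa_i^\pm=\mu^{\pm1/2}$, and let the letters commute. We define $a_{ij}$ by the first of the following equations. The second then follows from (B.4):
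$$\mathbf A=-\mu^{1/2}B,\qquad \hat{\mathbf A}=-\mu^{1/2}U^{1/2}\hat B. \tag{B.5}$$

Let $\beta$ also denote the braid operator on $\mathcal F$, with the first generator of the braid word acting first.

**Lemma.** *The following operator identities hold, with coefficients independent of $N$.*

*(a) $x_ku=\sum_l\mathsf D_{kl}(u)x_l$ for $u\in\mathcal A$. Here $\mathsf D:\mathcal A\to\mathrm{Mat}_n(\mathcal A)$ is a homomorphism with $\mathsf D_{kl}(u)\equiv\delta_{kl}u$ modulo $v-1$.*

*(b) Any two letters satisfy $[\xi,\xi']=(v-1)C_{\xi\xi'}$ with $C_{\xi\xi'}\in\mathcal A$.*

*(c) $x_i\beta=\beta\sum_k\tilde\Phi_{ik}x_k$ and $B_{ij}\beta=\beta\,\tilde\phi_{ij}$. Here $\tilde\Phi_{ik},\tilde\phi_{ij}\in\mathcal A$ have classical specializations $\Phi^L_{ik}$ and $\phi_\beta(B_{ij})$.*

*Proof.* (a) It suffices to treat letters, and the claim is clear for $\kappa_i^\pm$. Fix $j$. By (B.3),
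$$Q_{ik}:=z\,x_ix_k\,c^{\varepsilon_{kj}}(1\otimes d_j)=B_{ij}x_k-z\delta_{kj}\,x_i\kappa_j^- .$$
We must rewrite $x_kB_{ij}=z\,x_kx_i(1\otimes d_j)$. For $i=k$ it equals $v^{-\varepsilon_{kj}}Q_{kk}$. For $i\ne k$ put $\eta=\mathrm{sgn}(k-i)$, so that $x_kx_i=x_ix_kc^\eta$. If $\eta=\varepsilon_{kj}$, we get $Q_{ik}$. Otherwise $\varepsilon_{ij}=\varepsilon_{kj}=-\eta$, and $c^\eta=c^{-\eta}+\eta z$ gives $Q_{ik}+\eta zQ_{ki}$. Each expression has the required form.

(b) Commutators involving $\kappa_i^\pm$ are clear. Composing (a) with $zd_l$ shows that
$$N_{ki,jl}:=z^2x_kx_i\,d_jd_l$$
is represented by an element of $\mathcal A$ congruent to $B_{ij}B_{kl}$ modulo $v-1$. By (B.2) it is a power of $v$ times $z^2x_ix_k\,c^e\,d_ld_j$, with $e\in\{0,\pm2\}$. Now $c^{\pm2}=1\pm zc^{\pm1}$, and $x_ix_kc^{\pm1}$ is a combination of $x_ix_k$ and $x_kx_i$. Hence $N_{ki,jl}-N_{ik,lj}$ is $v-1$ times a combination of $N$'s. Since $N_{ik,lj}$ is congruent to $B_{kl}B_{ij}$, this proves (b).

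(c) Let $\sigma$ be the crossing of strands $k$ and $k+1$. By (B.1), the monodromy of $V$ around strand $k$ satisfies
$$X_k^{\pm1}=v^{\mp2}\pm zv^{\mp1}\kappa_k^\pm d_kx_k .$$
Sliding the vertices through the crossing gives
$$\begin{aligned}
\sigma^{-1}x_{k+1}\sigma&=x_k,&\sigma^{-1}x_k\sigma&=x_{k+1}X_k^{-1},&\sigma x_{k+1}\sigma^{-1}&=x_kX_{k+1},\\
\sigma^{-1}d_{k+1}\sigma&=d_k,&\sigma^{-1}d_k\sigma&=X_kd_{k+1},&\sigma d_{k+1}\sigma^{-1}&=X_{k+1}^{-1}d_k .
\end{aligned}$$
The other $x_i$ and $d_i$ commute with $\sigma$, and the $\kappa_i^\pm$ are permuted. So conjugation can be carried out letter by letter within $\mathcal A$. Classically,
$$x_iX_k^{\pm1}\to x_i\pm\mu^{\pm1/2}B_{ik}x_k,\qquad z\,x_iX_k^{\pm1}d_j\to B_{ij}\pm\mu^{\pm1/2}B_{ik}B_{kj}.$$
By (B.5), $a_{ij}=-\mu^{1/2}B_{ij}$ for $i<j$ and $a_{ij}=\mu^{-1/2}B_{ij}$ for $i>j$. Substituting gives (3.1) and its inverse, with $x_i$ in the role of $a_{i*}$. For instance, $\sigma^{-1}x_k\sigma\to x_{k+1}-a_{k+1,k}x_k$ and $\sigma^{-1}B_{k,k+1}\sigma\to\mu^{-1}B_{k+1,k}$. Iterating along the braid word proves (c). ∎

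### B.2 Loop equations

The permutation of $\beta$ is an $n$-cycle. So for each word $w$ in the letters and each $r$, there is a unique $\vec r$ with $r_1=r$ whose colors are preserved by $\beta w$. Define
$$\tau(w)=\mathrm{Tr}_{\mathcal F_{\vec r}}(\beta w),$$
a function of $r$ and $N$, and extend linearly. Including the framing factor,
$$\tau(1)=v^{\omega r(N+r-1)}W_r .$$

The integer $r_i-r$ is additive in the letters of $w$. Hence $\alpha_i(w)=v^{r_i-r}w$ defines an automorphism of $\mathcal A$. Let $T$ be the shift $r\to r+1$, and put $T_1=T$ and $T_i=1$ for $i>1$. Then
$$\tau(w[\xi,\xi']w')=(v-1)\,\tau(wC_{\xi\xi'}w'), \tag{L1}$$
$$\tau(w\kappa_i^\pm)=e^{\pm s/2}\,\tau(\alpha_i^{\pm1}w), \tag{L2}$$
$$\tau(w\hat B_{ij})=T_i\sum_{k,l}\tau\big(\tilde\Phi_{ik}\mathsf D_{kl}(w)B_{lj}\big), \tag{L3}$$
$$\tau(wB_{ij})=T_iT_j^{-1}\,\tau(\tilde\phi_{ij}w). \tag{L4}$$

The first two are immediate. For (L3), cyclicity of the trace gives
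$$z\,\mathrm{Tr}_{V\otimes\mathcal F_{\vec r}}(\beta w\,d_jx_i)=z\,\mathrm{Tr}_{\mathcal F_{\vec r+e_i}}(x_i\,\beta w\,d_j),$$
and we move $x_i$ to the right using parts (c) and (a) of the lemma. For (L4) we carry $B_{ij}$ around the trace and use part (c).

## Appendix C. Solution of the loop equations

At fixed $r$ and $N$, each $B_{ij}$ and each $\kappa_i^\pm-1$ is $O(g_s)$. We use this to solve the loop equations by iteration, and then re-expand at fixed $s$ and $t$.

### C.1 The planar limit

Let $\mathcal D=\mathbb Q[[s,t,g_s]][T^{\pm1}]$, with $Ts=(s+g_s)T$. Let $\mathcal P$ be the free left $\mathcal D$-module on words, and extend $\tau$ to it $\mathcal D$-linearly. The *symbol* of an element of $\mathcal P$ is obtained by setting $g_s=0$ and letting the letters commute. It lies in the polynomial ring $\mathcal P_0$ on the letters over $\mathcal D_0=\mathbb Q[[s,t]][T^{\pm1}]$.

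Let $I\subset\mathcal P_0$ be the ideal generated by the symbols
$$\kappa_i^\pm-e^{\pm s/2},\qquad E_{ij}=\hat B_{ij}-T_i\sum_k\tilde\Phi_{ik}B_{kj},\qquad E'_{ij}=B_{ij}-T_iT_j^{-1}\tilde\phi_{ij}.$$
By (L2)–(L4), every element of $I$ is the symbol of an element of $\ker\tau$. By (L1), an element with zero symbol has its trace in $g_s\tau(\mathcal P)$. Thus
$$\text{symbol}(u)\in I\quad\Longrightarrow\quad\tau(u)\in g_s\tau(\mathcal P). \tag{C.1}$$

**Eliminating the mesons.** Let $\mathfrak n\subset\mathcal P_0$ be the ideal generated by $s$, $t$, the $B_{ij}$ and the $\kappa_i^\pm-1$. Every element of $\mathfrak n^m$ has a lift to $\mathcal P$ whose trace is $O(g_s^m)$ at fixed $r,N$.

Modulo $\mathfrak n$ we have $\tilde\Phi_{ik}=\delta_{k,\pi(i)}$ for an $n$-cycle $\pi$. So, modulo $I+\mathfrak n^2$,
$$\kappa_i^\pm-1\equiv\pm s/2,\qquad B_{jj}\equiv s,\qquad B_{ij}\equiv T_iB_{\pi(i)j}\quad(i\ne j). \tag{C.2}$$
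Repeating the last relation brings the first index to $j$. Each $B_{ij}$ is therefore congruent to $s$ or $Ts$. By induction,
$$\mathcal P_0=\mathcal D_0+I+\mathfrak n^m\qquad\text{for every }m. \tag{C.3}$$
Together with (C.1), this gives $\tau(\mathcal P)\subset\mathcal D\tau(1)+g_s\tau(\mathcal P)+O(g_s^m)$. Iterating $m$ times, we obtain at fixed $r,N$
$$\tau(\mathcal P)\subset\mathcal D\,\tau(1)+O(g_s^m)\qquad\text{for every }m. \tag{C.4}$$

**Existence of the limit.** Let $\mathcal E$ be the ring of series $\sum_{d\ge0}g_s^df_d(r,N)$ in which $f_d$ is a rational function of degree at most $d$. Here degree means that of the numerator minus that of the denominator. We compare each coefficient only for sufficiently large $r$.

The ring $\mathcal E$ contains $\mathbb Q[[s,t,g_s]]$ and is stable under $T^{\pm1}$. By (3.3), the ratio $Y=T\tau(1)/\tau(1)$ is a unit in $\mathcal E$. This is where Theorem 1 enters. It follows that $\mathcal D\tau(1)\subset\mathcal E\tau(1)$, and (C.4) gives
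$$\langle u\rangle:=\tau(u)/\tau(1)\in\mathcal E\qquad\text{for all }u\in\mathcal P .$$

Substituting $r=s/g_s$ and $N=t/g_s$ embeds $\mathcal E$ in $\mathbb K[[g_s]]$, where $\mathbb K=\mathbb Q(t/s)((s))$. Write
$$\langle u\rangle=\sum_kg_s^k\langle u\rangle_k,\qquad Y=\sum_kg_s^kY_k .$$
The term $g_s^df_d$ is homogeneous of degree $d$ in $(s,t,g_s)$. Therefore
$$\tau(u)=O(g_s^m)\text{ at fixed }r,N\quad\Longrightarrow\quad\langle u\rangle_k=O(s^{m-k}). \tag{C.5}$$

**Factorization.** By (C.1), the functional $\langle\cdot\rangle_0$ descends to $\mathcal P_0/I$. On $\mathcal D_0$ it is the ring homomorphism $T\mapsto Y_0$. By (C.5), it sends $\mathfrak n^m$ to $O(s^m)$. Equation (C.3) then shows that it is multiplicative modulo $s^m$ for every $m$. Hence it is a ring homomorphism.

The planar vevs of the letters thus solve $E_{ij}=E'_{ij}=0$ with $T=Y_0$. By (B.5), these are the first two equations of (3.2), with $\Lambda$ replaced by
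$$\Lambda'=U^{1/2}\,\mathrm{diag}(Y_0,1,\dots,1).$$
Since $Y_0=\mu^\omega U^{-(\omega+1)/2}\lambda_0$, we have $\det\Lambda'=\det\Lambda$ at $\lambda=\lambda_0$.

Under a rescaling $a_{ij}\to b_ia_{ij}/b_j$, the entry $\Phi^L_{ik}$ scales by $b_{\pi(i)}/b_k$, and $\phi_\beta(a_{ij})$ scales by $b_{\pi(i)}/b_{\pi(j)}$. The rescaled values solve the same equations with $\Lambda'_i$ multiplied by $b_i/b_{\pi(i)}$. Because $\pi$ is an $n$-cycle, we can choose the $b_i$ so that $\Lambda'$ becomes $\Lambda$. This gives the augmentation.

**Algebraicity.** Consider the square system
$$\kappa_i^\pm-e^{\pm s/2}=0,\qquad E_{ij}=0\ \ (i\ne j),\qquad E_{11}=0 \tag{C.6}$$
in the letters and $T$. Its coefficients lie in $\mathbb Q(\mu^{1/2},U^{1/2})$.

Leave out $E_{11}$ for the moment. By (C.2), the Jacobian of the other equations in the letters is unipotent modulo $s$ at our solution. Using them to eliminate the letters turns $E_{11}$ into $s+t-Ts$, plus terms of order at least two in $s,t$. The full Jacobian determinant is thus $\pm s+O(s^2)$, which is nonzero.

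A nondegenerate solution of a square polynomial system is algebraic over the coefficient field. So $\mu^{1/2}$, $U^{1/2}$, $Y_0$ and the planar vevs of the letters generate a finite extension $\mathbb L\subset\mathbb K$ of $\mathbb Q(\mu,U)$. Being algebraic, it is stable under $\partial_s$.

### C.2 All orders

From now on, orders in $g_s$ are taken at fixed $s,t$. Extend $\langle\cdot\rangle$ linearly to the free algebra on the letters over $\mathbb L[[g_s]]$. Call $\xi-\langle\xi\rangle_0$ a *centered letter*. Let $\mathfrak m$ be the two-sided ideal generated by the centered letters and $g_s$.

**Step 1: $\langle\mathfrak m^{2k}\rangle=O(g_s^k)$.** This holds for $k=0$. Assume it for some $k$.

After division by $\tau(1)$, the shift $T$ acts as $f\mapsto Yf(s+g_s)$. Equations (L1) and (L2) extend linearly to the new coefficients. So does (L3), provided that for $i=1$ the coefficients of $w$ on the right are shifted by $s\to s-g_s$.

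This shift, the $\alpha_i^{\pm1}$ and $\mathsf D$ are all homomorphisms congruent to the identity modulo $g_s$. They therefore change an element of $\mathfrak m^{2k+1}$ by elements of $g_s\mathfrak m^{2k}$. By (L1), moving a letter through such an element costs a vev of the same kind. All these errors are $O(g_s^{k+1})$ by hypothesis. Replacing $T$ by $Y_0$ on a vev of order $g_s^k$ makes an error of the same order. Hence
$$\langle uE\rangle=O(g_s^{k+1})\qquad\text{for }u\in\mathfrak m^{2k+1}, \tag{C.7}$$
where $E$ is any equation of (C.6) at $T=Y_0$, with its letters in any order.

Let $\mathcal O=\mathbb L\cap\mathbb Q(t/s)[[s]]$. The Jacobian in the letters is invertible over $\mathcal O$. So, as a commutative polynomial, each centered letter is an $\mathcal O$-linear combination of such $E$'s and of products of two or more centered letters.

Apply this to the last factor of a product of $\ell\ge2k+2$ centered letters. By (C.7), the value of $\langle\cdot\rangle_k$ on the product is an $\mathcal O$-linear combination of its values on longer products. On products of length $\ell'$ these values are $O(s^{\ell'-k})$, by (C.5). Iterating shows that the original value is divisible by every power of $s$, so it vanishes.

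The remaining spanning elements of $\mathfrak m^{2k+2}$ lie in $g_s\mathfrak m^{2k}$, where the hypothesis applies directly. This completes the induction.

**Step 2: $Y_k$ and all $\langle w\rangle_k$ lie in $\mathbb L$.** We know this for $k=0$. Let $k\geq 1$ and assume it for all lower orders. Let $L(w)$ and $\bar Y$ be the classes of $\langle w\rangle_k$ and $Y_k$ in the $\mathbb L$-vector space $\mathbb K/\mathbb L$.

Take the coefficient of $g_s^k$ in the loop equations and reduce modulo $\mathbb L$. All terms built from lower orders and their $s$-derivatives drop out. Equation (L1) shows that $L$ descends to commutative polynomials in the letters. Equations (L2) and (L3) give
$$L(uE)+\langle u\,\partial_TE\rangle_0\,\bar Y=0 \tag{C.8}$$
for each equation $E$ of (C.6) at $T=Y_0$.

Let $\mathfrak m_0$ be the maximal ideal of the planar solution, and let $I_0$ be the ideal generated by these $E$. By (C.8), $L$ kills $\mathfrak m_0I_0$. By Step 1, it kills $\mathfrak m_0^{2k+2}$. Since $\mathfrak m_0=I_0+\mathfrak m_0^2$, it kills $\mathfrak m_0^2$. Also $L(1)=0$, because $\langle1\rangle=1$.

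With $u=1$, equation (C.8) now says that the Jacobian of (C.6) annihilates the vector formed by the $L(\xi)$ and $\bar Y$. This Jacobian is invertible over $\mathbb L$. Hence $L=0$ and $\bar Y=0$.

Finally $\lambda_k=\mu^{-\omega}U^{(\omega+1)/2}Y_k\in\mathbb L$, which completes the proof of Theorem 2. ∎
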